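\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\we}{{\textstyle\bigwedge}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{fact}{Facts}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Discrete monodromy groups of $F_D$ and $E(k,n)$]
{The discrete monodromy groups of Lauricella's function $F_D$
and of the hypergeometric systems $E(k,n)$}
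\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For real exponents, the monodromy group of the hypergeometric system $E(k,n)$
preserves a Hermitian intersection form of twisted cycles.
We determine all real non-integral exponents for which this group is discrete,
for every $k$, every $n\ge 6$ and every signature.
This completes the lists of Schwarz, Picard, Deligne and Mostow.
For Lauricella's $F_D$ with signature $(p,q)$, $p,q\ge2$, every discrete
monodromy group other than the hyperelliptic one is an arithmetic lattice
in $PU(p,q)$, and exactly $38$ systems of exponents give cocompact lattices.
\end{abstract}
\maketitle

\section{Introduction}
Lauricella's hypergeometric series in $m$ variables is
$$
F_D(a,b,c;x)=\sum_{\nu\in\N^m}
\frac{(a,\nu_1+\cdots+\nu_m)(b_1,\nu_1)\cdots(b_m,\nu_m)}
{(c,\nu_1+\cdots+\nu_m)(1,\nu_1)\cdots(1,\nu_m)}\,x^\nu,
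$$
where $(a,j)=a(a+1)\cdots(a+j-1)$. It is an integral of a product of powers of
$n=m+3$ linear forms on $\P^1$, whose exponents modulo $\Z$ are
$$\mu=(b_1+\cdots+b_m-c,\ -b_1,\dots,-b_m,\ c-a,\ a).$$
More generally, the integrals of a product of powers of $n$ linear forms on
$\P^{k-1}$ satisfy the Aomoto--Gelfand system $E(k,n)$; the system of $F_D$
is $E(2,n)$. When the exponents are real and non-integral,
the intersection form of twisted cycles is Hermitian, and the projective
monodromy group $\G(k,\mu)$ lies in a group $PU(p,q)$.
The classical question, which must be answered before one can look for
automorphic functions inverting the integrals, is for which $\mu$ the group
$\G(k,\mu)$ is discrete.

In this paper, we answer this question for $n\ge6$ and $2\le k\le n-2$;
the cases $n\le5$ are known. Up to the order and a common sign of the
exponents, $\G(k,\mu)$ is discrete exactly in the following cases:
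\begin{itemize}
\item[(a)] $4\mu=0$ or $6\mu=0$;
\item[(b)] $\mu=\dfrac{u}{d}(a_1,\dots,a_n)$, where
$(u,d)=(3,8),(3,10),(5,12)$ and $a_1,\dots,a_n$ are positive integers with sum $d$;
\item[(c)] $\mu=\frac1{14}(5,5,5,5,11,11)$ or $\mu=\frac1{18}(7,7,10,10,10,10)$;
\item[(d)] $\mu=\frac1{12}(3,3,3,3,5,7)$ and $k=2,4$;
\end{itemize}
see Theorem \ref{th:main}. Case (d) is the non-arithmetic lattice of
Deligne and Mostow in $PU(1,3)$. In all the other cases the group is contained
in an arithmetic lattice. For $F_D$ with $p,q\ge2$ and
$\mu\ne(\frac12,\dots,\frac12)$, we show that a discrete monodromy group
is itself a lattice; see Theorem \ref{th:FD}. The cocompact ones are listed in
Corollary \ref{cor:38}.

The question has a long history for the signatures $(0,q)$ and $(1,q)$.
For Gauss's function it goes back to Schwarz; see also \cite{Kn}.
The finite monodromy groups of $F_D$ are found in \cite{CW}.
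For $F_D$ with signature $(1,q)$, the sufficient conditions of Picard
were developed in \cite{DM} and \cite{Mo1}, and the classification was finished
in \cite{Mo2} and \cite{S}. These works use the fact that the
Schwarz map is a local isomorphism to a ball. For $p,q\ge2$ the number
$p+q-1$ of variables is less than the dimension $pq$ of the symmetric space,
and this method is not available. For $E(3,6)$, the exponents
$(\frac12,\dots,\frac12)$ and $(\frac16,\dots,\frac16)$ are studied in
\cite{MSY} and \cite{MSTY}.

In general signature, McMullen \cite{Mc} studied discreteness and arithmeticity
for $k=2$ when $n-1$ of the exponents are equal, and he asked when the monodromy
group is arithmetic. Zariski closures are determined in \cite{MN} and
\cite{X}. Arithmeticity is proved in \cite{V1}, \cite{V2} and \cite{MN} under
conditions which force a partial sum of the exponents to be an integer.
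These proofs need unipotent elements, and the $38$ groups of
Corollary \ref{cor:38} have none.

We describe circuit transformations as reflections with respect to the
intersection form, as is done for Appell's $F_4$ in \cite{GM} and for $F_D$
in \cite{Ma}. When two of the $n$ points merge, we get a smaller monodromy
group acting on a hyperplane. We use Ratner's theorem to pass from this
hyperplane to the whole space; see Proposition \ref{prop:hyperplane}.
This step is an instance of a question of Nori, for which we refer
to \cite{CV}. The use of Ratner's theorem to prove that a discrete group is a
lattice goes back to Oh \cite{O}, and our reduction step follows the pattern of
the Euclidean algorithms for reflection groups, as in \cite{Al}.
Superrigidity then turns discreteness into a condition on fractional parts,
which we solve in Proposition \ref{prop:list}.

We do not decide whether the discrete groups have finite covolume when
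$3\le k\le n-3$. We also do not treat non-real exponents, or the
corresponding question for $F_4$.

\section{Twisted homology group of $E(k,n)$}
In this section, we fix the notation and recall what we need about the
monodromy. Let $n\ge4$, and let $\mu=(\mu_1,\dots,\mu_n)$ consist of nonzero
elements of $\R/\Z$ with sum $0$. For $I\subset\{1,\dots,n\}$, we set
$$
\mu_I=\sum_{i\in I}\mu_i,\qquad t_i=e^{2\pi\ii\mu_i},\qquad
t_I=\prod_{i\in I}t_i,\qquad |\mu|=\sum_{i=1}^n\langle\mu_i\rangle,
$$
where $\langle x\rangle\in[0,1)$ represents $x$.
We call $\mu$ \emph{definite} if $|\mu|=1$ or $|\mu|=n-1$, and
\emph{resonant} if $\mu_I=0$ for some nonempty proper subset $I$.
If $\mu$ is rational, $d$ denotes its order, $K=\Q(e^{2\pi\ii/d})$, and
$\mathcal O$ is the ring of integers of $K$. For $s\in(\Z/d)^\times$,
$\sigma_s$ is the automorphism of $K$ with $\sigma_s(t_i)=t_i^s$.

Consider $n$ hyperplanes in general position in $\P^{k-1}$, and the local system
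of rank one on their complement with local monodromies $t_1,\dots,t_n$.
Let $V(k,\mu)$ be its $(k-1)$-th homology group. By moving the hyperplanes,
we obtain the projective monodromy group
$\G(k,\mu)\subset PGL(V(k,\mu))$. It preserves the intersection form.
If $\mu$ is rational, homology with coefficients in $\mathcal O$ gives an
$\mathcal O$-lattice which is preserved by the linear circuit transformations,
and $\sigma_s$ carries the monodromy and the intersection form for $\mu$
to those for $s\mu$.

For $k=2$, we place the points at $x_1<\cdots<x_{n-1}$ and $x_n=\infty$.
The twisted cycles $\De_i$ on the segments $[x_i,x_{i+1}]$ $(1\le i\le n-2)$
form a basis of $V=V(2,\mu)$. The pure braid group of $x_1,\dots,x_{n-1}$
acts on $V$ through a linear group $M(\mu)$, whose projective image is
$\G(2,\mu)$. A \emph{reflection} with root $w\ne0$ for a Hermitian form $h$ is
an isometry $v\mapsto v+c\,h(v,w)w$ with $c\ne0$; we allow $h(w,w)=0$.

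\begin{fact}[\cite{DM}, \cite{KY}, \cite{Ma}; see also \cite{MN}, \cite{V2}]
\label{fact:FD}\leavevmode
\begin{itemize}
\item[(i)] A constant multiple $h$ of the intersection form on $V$ is Hermitian
of signature $(|\mu|-1,\,n-1-|\mu|)$. We have $h(\De_i,\De_j)\neq0$ for
$|i-j|=1$, and $h(\De_i,\De_j)=0$ for $|i-j|\ge2$.
\item[(ii)] The full twist along an arc joining $x_i$ and $x_j$ $(i,j<n)$ is a
reflection of determinant $t_it_j$, whose root is the twisted cycle on this arc.
These reflections generate $M(\mu)$. Their matrices have entries in
$\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ for a suitable normalization of the $\De_i$.
\item[(iii)] Take a disc in $\C$ containing exactly the points $x_i$ $(i\in I)$.
The cycles on arcs in this disc span a subspace $V_I$ of dimension $|I|-1$.
Let $M_I$ be generated by the corresponding reflections. The full twist
$z_I$ of the disc belongs to $M_I$, and its trace is $n-2+(|I|-1)(t_I-1)$.
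\item[(iv)] If $t_I\ne1$, then $V_I$ is non-degenerate, $z_I$ acts on $V_I$
as the scalar $t_I$, and $M_I$ acts on $V_I$ as the group $M(\nu)$ for
$\nu=((\mu_i)_{i\in I},-\mu_I)$. If $t_I=1$, then the radical of $V_I$ is the
line spanned by the twisted cycle on the boundary of the disc.
\end{itemize}
\end{fact}

When $I$ consists of consecutive indices, we take a round disc, so that $V_I$
is spanned by the $\De_i$ with $i,i+1\in I$.
Note that $M(\mu)$ is irreducible. Indeed, a nonzero invariant subspace is
not orthogonal to some $\De_i$. It contains this $\De_i$ by (ii), and then all of
them by (i).

\begin{fact}[\cite{T}, \cite{IK}, \cite{KY}, \cite{MSTY}]
\label{fact:wedge}
Regard $\P^{k-1}$ as the space of binary forms of degree $k-1$, and take the $n$
hyperplanes of forms vanishing at $x_1,\dots,x_n$.
\begin{itemize}
\item[(i)] We have $V(k,\mu)\simeq\we^{k-1}V$, the intersection form is a
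nonzero multiple of $\we^{k-1}h$, and $\G(k,\mu)$ contains
$\we^{k-1}\G(2,\mu)$.
\item[(ii)] Let $I=\{i,\dots,i+k-1\}\subset\{1,\dots,n-1\}$ with $t_I\ne1$.
Then $\G(k,\mu)$ contains the class of the reflection $R_I$ of determinant $t_I$
whose root is the simplex $\De_i\wedge\cdots\wedge\De_{i+k-2}$.
\end{itemize}
\end{fact}

We will compare discreteness with the following condition:
\begin{equation}
\label{eq:C}
\mu\textrm{ is rational, and }s\mu\textrm{ is definite for every }
s\in(\Z/d)^\times,\ s\ne\pm1.
\end{equation}

\begin{lemma}
\label{lem:basic}\leavevmode
\begin{itemize}
\item[(i)] If $\mu$ satisfies \eqref{eq:C}, then $\G(k,\mu)$ is discrete, and it
is contained in an arithmetic lattice.
\item[(ii)] If $\G(k,\mu)$ is discrete, then so is $\G(2,\mu)$.
\item[(iii)] If $\G(2,\mu)$ is discrete, then $\mu$ is rational and
$M(\mu)$ is discrete.
\end{itemize}
\end{lemma}
\begin{proof}
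(i) The conjugates of $\we^{k-1}h$ under $\sigma_s$ $(s\ne\pm1)$ are definite
up to a constant factor. Thus the unitary group of the $\mathcal O$-lattice is
an arithmetic lattice in $U(V(k,\mu))$. Its projective image is discrete, since
the center of $U(V(k,\mu))$ is compact.

(ii) The map $\we^{k-1}:PGL(V)\to PGL(\we^{k-1}V)$ is a closed embedding for
$2\le k\le n-2$.

(iii) If $t_it_j\ne1$, the reflection in Facts \ref{fact:FD} (ii) is
diagonalizable with eigenvalues $1$ and $t_it_j$. It generates a relatively
compact group, so its projective class has finite order. Hence $\mu_i+\mu_j$ is
rational for all $i<j<n$, and $\mu$ is rational because $n-1\ge3$.
Now $\det M(\mu)$ is finite, and so $M(\mu)$ is discrete.
\end{proof}

\section{Discrete subgroups of unitary groups}
In this section, $(V,h)$ is any Hermitian space of signature $(p,q)$;
the form $h$ is linear in the first variable.
For a totally isotropic subspace $Y\ne0$, let $N_Y$ be the group of isometries
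acting trivially on $Y$ and on $Y^\perp/Y$. It is the unipotent radical of the
stabilizer of $Y$, and we also regard it as a subgroup of $PU(V)$.
If $Y^\perp\ne Y$, the map $g\mapsto g-1$ identifies $N_Y/[N_Y,N_Y]$ with
$\mathrm{Hom}(Y^\perp/Y,Y)$.

For an isotropic vector $\ell\ne0$, we write $N_\ell=N_{\C\ell}$ and
$E=\ell^\perp/\C\ell$. Take $x$ with $h(x,\ell)=1$, and set
$\tau(g)=gx-x\in E$ for $g\in N_\ell$. This is independent of $x$, and
\begin{equation}
\label{eq:tau}
gy=y-h(y,\tau(g))\ell\quad(y\in\ell^\perp),\qquad
\tau(\g g\g^{-1})=\g\tau(g)\quad(\g\in U(V),\ \g\ell=\ell).
\end{equation}
If $E\neq0$, then $\tau$ identifies $N_\ell/[N_\ell,N_\ell]$ with $E$.

\begin{fact}
\label{fact:Lie}
Let $G$ be one of the groups $SU(p,q)$ and $PU(p,q)$ with $p,q\ge1$.
\begin{itemize}
\item[(i)] (Borel, Kazhdan--Margulis; \cite{Rag}) A lattice in $G$ is Zariski
dense in the real algebraic group $G$. If it has no unipotent element other than
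$1$, then it is cocompact.
\item[(ii)] (Auslander; \cite[Theorem 8.24]{Rag}) Let $N$ be a closed connected
solvable normal subgroup of a Lie group $P$. For a discrete subgroup of $P$,
the closure of its image in $P/N$ has solvable identity component.
\item[(iii)] (\cite{Rat}) Let $\La$ be a lattice in $G$, and let $L\subset G$ be
generated by unipotent one-parameter subgroups. Then $\overline{\La L}=\La F$
for a closed connected subgroup $F\supset L$ in which $\La\cap F$ is a lattice.
\item[(iv)] (\cite{BM}) If $p,q\ge2$, a discrete Zariski dense subgroup of $G$
which contains a lattice of some $N_Y$ is a lattice in $G$.
\item[(v)] (\cite{Mar}) If $p,q\ge2$ and $p',q'\ge1$, a homomorphism with Zariski
dense image from a lattice in $PU(p,q)$ to $PU(p',q')$ extends continuously
to $PU(p,q)$.
\end{itemize}
\end{fact}

For the rest of this section, we assume that $p,q\ge2$.

\begin{lemma}
\label{lem:horo}
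Let $\G\subset PU(V)$ be discrete. Suppose that $\G\cap N_Y$ spans
$N_Y/[N_Y,N_Y]$ over $\R$, and that $h$ pairs $Y$ and $\g Y$ perfectly for some
$\g\in\G$. Then $\G$ is a lattice. The second assumption holds if $Y$ is a
line and $\G$ is irreducible.
\end{lemma}
\begin{proof}
The discrete group $\G\cap N_Y$ is Zariski dense in the unipotent group $N_Y$,
so it is a lattice there \cite[Chapter II]{Rag}. The Zariski closure of $\G$
contains the opposite groups $N_Y$ and $N_{\g Y}$, which generate $PU(V)$.
Thus Facts \ref{fact:Lie} (iv) applies. For the last claim, note that the lines
$\g Y$ span $V$, so they do not all lie in $Y^\perp$.
\end{proof}

We now fix a discrete irreducible subgroup $M$ of $U(V)$ and a non-degenerate
hyperplane $W$. We regard $H=SU(W)$ as acting trivially on $W^\perp$,
and we assume the following.
\begin{itemize}
\item[(A)] The group $\La=M\cap H$ is cocompact in $H$. In some basis of $W$, it
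consists of matrices over the ring of integers of a cyclotomic field $K$.
\end{itemize}
Replacing $h$ by $-h$ if necessary, we take $f\in W^\perp$ with $h(f,f)=-1$.
Then $W$ has signature $(p,q-1)$. For an isotropic vector $\ell\ne0$, we set
$$\iota(\ell)=\inf_{v\in Mf}|h(v,\ell)|.$$

\begin{lemma}
\label{lem:reduction}
If $\iota(\ell)=0$ for every isotropic $\ell\neq0$, then $M$ is cocompact in $U(V)$.
\end{lemma}
\begin{proof}
Let $D$ be the symmetric space of $p$-dimensional positive subspaces of $V$.
For $z\in D$, we set $\|v\|_z^2=2h(v_z,v_z)-h(v,v)$, where $v_z$ is the
orthogonal projection of $v$ to $z$. Every $z\in D$ has the form
$$z=z'\oplus\C\,(e\cosh r+f\sinh r),\qquad r\ge0,$$
where $e\in W$, $h(e,e)=1$, and $z'$ is a maximal positive subspace of
$W\cap e^\perp$. For $v\in Mf$, we have
\begin{equation}
\label{eq:norm}
\|v\|_z^2=2|h(v,e\cosh r+f\sinh r)|^2+2h(v_{z'},v_{z'})+1,\qquad
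\|f\|_z^2=2\sinh^2r+1.
\end{equation}
The group $H$ is transitive on the pairs $(e,z')$, so the space of these pairs
is compact modulo $\La$. Thus $D_C=\{z\mid\|f\|_z\le C\}$ is compact modulo
$\La$ for every $C$.

We claim that, for some $C$, every $z\notin D_C$ admits $v\in Mf$ with
$\|v\|_z\le\frac12\|f\|_z$. Otherwise there are points $z_j$ with $r_j\to\infty$
such that $\|v\|_{z_j}>\frac12\|f\|_{z_j}$ for all $v\in Mf$. We move them by
$\La$ and pass to a subsequence, so that $(e_j,z_j')$ converges to a pair
$(e,z')$. By \eqref{eq:norm}, $\|v\|_{z_j}/\|f\|_{z_j}$ converges to
$|h(v,e+f)|$ for each $v\in Mf$. Hence $\iota(e+f)\ge\frac12$. Since $e+f$ is
isotropic, this is a contradiction.

If $v=\g f$ is as in the claim, then
$\|f\|_{\g^{-1}z}\le\frac12\|f\|_z$. By repeating this step, we move any point
into $D_C$. Thus $M\backslash D$ is compact.
\end{proof}

Suppose next that $\iota(\ell)>0$. For each $v\in Mf$, the plane $\C\ell+\C v$
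has signature $(1,1)$. Let $L_v\simeq SU(p-1,q-1)$ be the special unitary group
of its orthogonal complement. After multiplying $\ell$ by a constant, we have
$\ell=e+f$ with $e\in W$ and $h(e,e)=1$. We identify $E$ with the indefinite
space $W\cap e^\perp$. Since $M$ is irreducible, we can fix $v_0\in Mf$ which is
not proportional to $f$. Let $\alpha f$ be its component in $W^\perp$.
Since $\dim W\ge3$, Witt's theorem gives
\begin{equation}
\label{eq:orbit}
Hv_0=\{\beta e+y+\alpha f\mid \beta\in\C,\ y\in E,\ (\beta,y)\ne0,\
|\beta|^2+h(y,y)=|\alpha|^2-1\}.
\end{equation}
Note that $h(\beta e+y+\alpha f,\ell)=\beta-\alpha$.

\begin{lemma}
\label{lem:Ratner}
If $\iota(\ell)>0$, then $M\cap L_v$ is a lattice in $L_v$ for every $v\in Mf$.
\end{lemma}
\begin{proof}
Since $\iota$ is $M$-invariant, it is enough to treat $v=f$. We apply
Facts \ref{fact:Lie} (iii) to $L=L_f\subset H$. As an $L$-module,
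$$\mathrm{Lie}(H)=\mathrm{Lie}(L)\oplus\R Z\oplus\{X_y\mid y\in E\},\qquad
X_y(w)=h(w,e)y-h(w,y)e,$$
where $Z$ generates the center of $F_1=S(U(\C e)\times U(E))$. The three
summands have no irreducible constituent in common, so $\mathrm{Lie}(F)$ is the
sum of its intersections with them.

Suppose that $E'=\{y\mid X_y\in \mathrm{Lie}(F)\}$ is nonzero. Then either
$E'=E$, or $L\simeq SL_2(\R)$ and $E'$ is an invariant real form of $E$, on which
$h$ is $\ii$ times a symplectic form. In both cases, there are $y,y'\in E'$ with
$\mathrm{Im}\,h(y,y')\ne0$. Then $[X_y,X_{y'}]e\ne0$, and so
$Z\in\mathrm{Lie}(F)$. Since $\mathrm{ad}\,Z$ multiplies $y$ by a nonzero
imaginary number, we get $E'=E$. Therefore $F$ is $L$, $F_1$ or $H$.

If $F=H$, then $\La\ell$ is dense in $H\ell$. By taking $\beta=\alpha$ and
$h(y,y)=-1$ in \eqref{eq:orbit}, we find $g\in H$ with
$h(v_0,g^{-1}\ell)=h(gv_0,\ell)=0$. Thus $|h(\g^{-1}v_0,\ell)|=|h(v_0,\g\ell)|$
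$(\g\in\La)$ takes arbitrarily small values, which contradicts $\iota(\ell)>0$.

If $F=F_1$, the commutator subgroup of the lattice $\La\cap F_1$ is Zariski dense
in $L$. Its fixed space in $W$ is $\C e$, so this line is defined over $K$.
The eigenvalue on $e$ of an element of $\La\cap F_1$ is then an integer of
$K$ with absolute value $1$. As $K$ is abelian, all its conjugates have absolute
value $1$, and it is one of the finitely many roots of unity in $K$.
Hence $\La\cap L$ has finite index in $\La\cap F_1$, and it is a lattice in $L$.
If $F=L$, there is nothing to prove.
\end{proof}

\begin{lemma}
\label{lem:translation}
If $\iota(\ell)>0$, then $\tau(M\cap N_\ell)$ spans $E$ over $\R$.
\end{lemma}
\begin{proof}
Let $P$ be the stabilizer of the vector $\ell$ in $SU(V)$. The map
$\pi:P\to SU(E)$ has kernel $N_\ell$, and it is an isomorphism on each $L_v$.
By Lemma \ref{lem:Ratner}, each $\La_v=\pi(M\cap L_v)$ is a lattice in $SU(E)$.
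The identity component of the closure of $\pi(M\cap P)$ is solvable, and it is
normalized by the Zariski dense group $\La_f$. Hence it is trivial. Thus
$\pi(M\cap P)$ is discrete, and every $\La_v$ has finite index in it.

Let $\Sigma$ be the real span of $\tau(M\cap N_\ell)$. By \eqref{eq:tau}, it is
invariant under $\La_f$, and therefore under $SU(E)$. For $v\in Mf$, set
$\hat v=v/h(v,\ell)$, and let $\xi_v\in E$ be the class of $\hat v-\hat f$.
An element $g\in\La_v\cap\La_f$ has lifts $\g\in M\cap L_f$ and
$\g'\in M\cap L_v$. They satisfy $\g'\g^{-1}\in N_\ell$ and
$$\tau(\g'\g^{-1})=\g'\hat f-\hat f=(1-g)\xi_v.$$
Thus the class of $\xi_v$ in $E/\Sigma$ is fixed by the lattice $\La_v\cap\La_f$,
and hence by $SU(E)$. By complete reducibility, $E/\Sigma$ has no nonzero fixed
vector. This shows that $\xi_v\in\Sigma$.

For $v=\beta e+y+\alpha f$, we have $\xi_v=y/(\beta-\alpha)$. So the real
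algebraic condition
$$(\bar\beta-\bar\alpha)\,y\in\Sigma$$
holds on $\La v_0$, and by Zariski density it holds on $Hv_0$. The set
\eqref{eq:orbit} contains a vector with $\beta\ne\alpha$ and $y\ne0$, and it is
stable under multiplication of $y$ by any number of absolute value $1$.
Hence the invariant complex subspace $\Sigma\cap\ii\,\Sigma$ is nonzero, and it
must be $E$.
\end{proof}

\begin{proposition}
\label{prop:hyperplane}
Let $p,q\ge2$, and let $M$ be a discrete irreducible subgroup of $U(V)$ satisfying
{\rm (A)}. Then the image of $M$ in $PU(V)$ is a lattice.
\end{proposition}
\begin{proof}
If $\iota$ vanishes identically, use Lemma \ref{lem:reduction}. Otherwise,
use Lemmas \ref{lem:translation} and \ref{lem:horo}.
\end{proof}

\section{Monodromy group of $F_D$}
We return to $V=V(2,\mu)$. We say that $\mu$ has \emph{higher rank} if
$3\le|\mu|\le n-3$, that is, if both entries of the signature are at least $2$.

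\begin{lemma}
\label{lem:rigid}
Let $\mu$ be rational, and suppose that $\G(k,\mu)$ is a lattice in $PU(p,q)$
with $p,q\ge2$. If $s\in(\Z/d)^\times$ and $s\mu$ is not definite, then there are
$\e=\pm1$ and $g\in GL_{p+q}(\C)$ such that
$$\sigma_s(R)=g\,\sigma_\e(R)\,g^{-1}$$
for every reflection $R\in GL_{p+q}(K)$ whose class lies in $\G(k,\mu)$.
If $k=2$, then $\mu$ satisfies \eqref{eq:C}.
\end{lemma}
\begin{proof}
The group $\G(k,\mu)$ is Zariski dense in $PGL_{p+q}(\C)$, and so is its conjugate
$\G(k,s\mu)$. The latter lies in a noncompact group $PU(p',q')$. By
Facts \ref{fact:Lie} (v), $\sigma_s$ agrees on $\G(k,\mu)$ with a continuous
isomorphism $PU(p,q)\to PU(p',q')$. Its complexification is an inner automorphism
of $PGL_{p+q}(\C)$, possibly composed with the inverse transpose. On a unitary
group, the inverse transpose is conjugate to complex conjugation. Thus the stated
identity holds up to a scalar factor. This factor is $1$, since a reflection has
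the eigenvalue $1$ with multiplicity at least $p+q-1\ge3$.

For $k=2$, the identity extends to the group $M(\mu)$ generated by reflections.
By comparing the traces of $z_I$ for $|I|=2,3$, we get $t_I^s=t_I^\e$ for all
such $I\subset\{1,\dots,n-1\}$. Hence $t_i^s=t_i^\e$ for every $i$, and $s=\e$.
\end{proof}

The next lemma is a variant of the constructions of unipotent elements in
\cite{V2} and \cite{MN}.

\begin{lemma}
\label{lem:resonant}
Let $n\ge5$, and let $\mu\ne(\frac12,\dots,\frac12)$ be resonant. Then there is
an isotropic vector $\delta\in V$ such that $\tau(\G(2,\mu)\cap N_\delta)$ spans
$E=\delta^\perp/\C\delta$ over $\R$.
\end{lemma}
\begin{proof}
We divide the indices into nonempty sets $S$ and $T$ with $\mu_S=\mu_T=0$.
If two of the exponents are $\frac12$, we let $S$ consist of these two.
Then each of $S$ and $T$ either has two elements, or contains an index $i$ with
$t_i\notin\R$. We may assume that $T=\{1,\dots,l\}$. Let $\delta$ be the twisted
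cycle on a circle separating $T$ from $S$. It spans the radical of $V_T$, and
$$E=E_T\oplus E_S,\qquad E_T=V_T/\C\delta,\quad
E_S=\C\De_{l+1}+\cdots+\C\De_{n-2}$$
is an orthogonal decomposition into spaces of dimensions $|T|-2$ and $|S|-2$.
We can exchange the roles of $S$ and $T$ by sending a point of $T$ to infinity,
which does not change the projective group. It is therefore enough to show that
the span $\Sigma$ of $\tau(M_T\cap N_\delta)$ is $E_T$ when $l\ge3$.

The group $M_T$ fixes $\delta$ and acts trivially on $E_S$ and on $V/V_T$.
In particular, $\Sigma\subset E_T$. For $i\in T$, take a disc for $T-\{i\}$ inside
the disc for $T$. The space $V_{T-\{i\}}$ is non-degenerate, so it is a complement
of $\C\delta$ in $V_T$. Thus $z_{T-\{i\}}$ acts on $E_T$ as the scalar $t_i^{-1}$.

Let $z=z_{T-\{l\}}$, and let $R$ be the twist along $\De_{l-1}$. Since $z$ is
scalar on $E_T$, the commutator $RzR^{-1}z^{-1}$ belongs to $N_\delta$.
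The eigenspace of $z$ in $V_T$ with eigenvalue $t_l^{-1}$ is spanned by
$\De_1,\dots,\De_{l-2}$, and $R\De_{l-2}$ is not in it. So $R$ and $z$ do not
commute on $V_T$, and $\Sigma\ne0$ by \eqref{eq:tau}.

The space $\Sigma$ is invariant under $M_T$, and in particular under some non-real
scalar $t_i^{-1}$. Hence it is a complex subspace. Since $M_{T-\{l\}}$ is
irreducible on $V_{T-\{l\}}\simeq E_T$, we have $\Sigma=E_T$.
\end{proof}

The following is known from \cite{DM} and \cite{Mo2}; we include a short proof.

\begin{lemma}
\label{lem:ball}
Let $\mu$ be non-resonant with $|\mu|=2$ or $|\mu|=n-2$. If $\G(2,\mu)$ is
discrete, then it is cocompact.
\end{lemma}
\begin{proof}
The Schwarz map is a multivalued local isomorphism from the moduli space
$\mathcal M_{0,n}$ to the ball $B^{n-3}$ \cite[\S3]{DM}. The boundary of
$\overline{\mathcal M}_{0,n}$ has normal crossings, and the local monodromies
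along it are twists $z_I$. They have finite order, since $\mu$ is rational and
non-resonant. On a finite branched covering of a small polydisc at a boundary
point, the Schwarz map is single-valued and bounded. It extends holomorphically,
with values in $B^{n-3}$ by the maximum principle. We obtain a holomorphic map
$\overline{\mathcal M}_{0,n}\to\G(2,\mu)\backslash B^{n-3}$. By Remmert's theorem,
its image is a compact analytic subset. Since it has interior points, it is the
whole quotient.
\end{proof}

\begin{theorem}
\label{th:FD}
Let $\mu\ne(\frac12,\dots,\frac12)$ have higher rank. The following are
equivalent:
\begin{itemize}
\item[(i)] $\G(2,\mu)$ is discrete;
\item[(ii)] $\G(2,\mu)$ is an arithmetic lattice in $PU(V)$;
\item[(iii)] $\mu$ satisfies \eqref{eq:C}.
\end{itemize}
Under these conditions, $\G(2,\mu)$ is cocompact if and only if $d\ne3,4,6$.
\end{theorem}
\begin{proof}
We begin with two observations. Let $\varphi$ be Euler's function.

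First, if $\varphi(d)\le2$, then $\mu$ is resonant. Indeed, if it is not, the $n$
sums $\mu_1+\cdots+\mu_j$ are distinct for every ordering of the exponents. Since
$n\ge6\ge d$, we have $n=d=6$, and these sums exhaust $\frac16\Z/\Z$. Exchanging
$\mu_1$ and $\mu_2$ affects only the first sum, so $\mu_1=\mu_2$. Thus
$\mu=\pm(\frac16,\dots,\frac16)$, which does not have higher rank.

Second, suppose that $\G(2,\mu)$ is a lattice. Then \eqref{eq:C} holds by
Lemma \ref{lem:rigid}, and the lattice is arithmetic by Lemma \ref{lem:basic} (i).
If $\varphi(d)>2$, some $s\mu$ is definite. Then all elements of $M(\mu)$ are
semisimple, and the lattice is cocompact. If $\varphi(d)\le2$, it contains
nontrivial unipotent elements by Lemma \ref{lem:resonant}, so it is not cocompact.

Since (iii) implies (i), it remains to prove that a discrete $\G(2,\mu)$ is a
lattice. For resonant $\mu$, this follows from Lemmas \ref{lem:resonant} and
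\ref{lem:horo}. For non-resonant $\mu$, we use induction on $n$. Set
$$I=\{1,\dots,n-2\},\qquad W=V_I,\qquad
\nu=(\mu_1,\dots,\mu_{n-2},\mu_{n-1}+\mu_n).$$
Then $W$ is a non-degenerate indefinite hyperplane, and $\nu$ is non-resonant.
The subgroup $M_I$ of the discrete group $M(\mu)$ acts trivially on $W^\perp$,
and it acts on $W$ as $M(\nu)$. Thus $\G(2,\nu)$ is discrete. If $\nu$ does not
have higher rank, $\G(2,\nu)$ is cocompact by Lemma \ref{lem:ball}; this is always
the case for $n=6$. If $\nu$ has higher rank, $\G(2,\nu)$ is a lattice by
induction, and it is cocompact by the two observations. As $\det M_I$ is finite,
$M(\mu)\cap SU(W)$ is cocompact in $SU(W)$. By Facts \ref{fact:FD} (ii),
condition (A) holds, and Proposition \ref{prop:hyperplane} completes the proof.
\end{proof}

\begin{remark}
\begin{enumerate}
\item For $\mu=(\frac12,\dots,\frac12)$, the group $M(\mu)$ has finite index in
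$Sp_{n-2}(\Z)$ by \cite{AC}. It is discrete, but it is not a lattice in $U(V)$
for $n\ge6$.
\item For all other rational $\mu$ of higher rank, $\G(2,\mu)$ is Zariski dense
in $PU(V)$ by \cite{MN}. Hence it is either an arithmetic lattice or
topologically dense.
\end{enumerate}
\end{remark}

\section{Exponents with definite conjugates}
In this section, we solve \eqref{eq:C} for $n\ge6$. Let $\|x\|$ be the distance
from $x$ to $\Z$. A definite $\nu$ satisfies $\sum_i\|\nu_i\|\le1$.
For $m\ge2$, let $A(m)$ and $B(m)$ be the mean and the maximum of $\|j/m\|$ over
$j\in(\Z/m)^\times$. We apply M\"obius inversion to
$\sum_{j=1}^m\|j/m\|=\lfloor m^2/4\rfloor/m$. For odd $b$, this gives
\begin{equation}
\label{eq:mean}
A(b)=\frac{1-\rho(b)}4,\qquad A(2b)=\frac{1+\rho(b)}4,\qquad
\rho(b)=\frac1{b^2}\prod_{r\mid b,\ r\ \mathrm{prime}}(-r),
\end{equation}
and $A(m)=\frac14$ if $4\mid m$. In particular, $A(6)=B(6)=\frac16$, and
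$A(m)>\frac16$ for $m\ne6$.

\begin{lemma}
\label{lem:bound}
If $n\ge6$ and $\mu$ satisfies \eqref{eq:C}, then $\varphi(d)\le6$.
\end{lemma}
\begin{proof}
Assume that $\kappa=\varphi(d)/2\ge4$, and let $m_i$ be the order of $\mu_i$.
By summing $\sum_i\|s\mu_i\|\le1$ over the $\kappa-1$ classes $\pm s\ne\pm1$, we get
\begin{equation}
\label{eq:sum}
\sum_{i=1}^n\bigl(\kappa A(m_i)-B(m_i)\bigr)\le\kappa-1\le\frac{n(\kappa-1)}6.
\end{equation}
We claim that $B(m)<5A(m)-\frac23$ for $m\ne6$. This is clear if
$A(m)\ge\frac14$. If $m$ is odd and $A(m)<\frac14$, then $m\ge15$, so
$A(m)\ge\frac7{30}$, while $B(m)<\frac12$. If $m=2b$ with odd $b\ge5$, the claim
follows from $A(m)\ge\frac14-\frac1{4b}$ and $B(m)=\frac12-\frac1b$.

Suppose that $\kappa\ge5$. The claim gives
$\kappa A(m)-B(m)>(\kappa-1)/6$ for $m\ne6$, and equality holds for $m=6$.
Then \eqref{eq:sum} forces $d=6$, a contradiction.

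Thus $\kappa=4$, and $d$ is $15$, $16$, $20$, $24$ or $30$. For a divisor $m\ge2$
of $16$, $20$ or $24$, formula \eqref{eq:mean} gives $4A(m)-B(m)\ge\frac12$, with
strict inequality if $4\mid m$. So \eqref{eq:sum} excludes these three values
of $d$.

For $d=15,30$, we set $\psi(x)=30\,(6\|7x\|+5\|11x\|+3\|13x\|)$.
Since $7\mu$, $11\mu$ and $13\mu$ are definite, we have
$\sum_i\psi(\mu_i)\le420$. The values of $\psi$ are as follows.
{\small
$$\begin{array}{|c|ccccccccccccccc|}
\hline
j&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15\\
\hline
\psi(\pm j/30)&136&136&96&106&70&138&134&76&72&140&104&114&74&74&210\\
\hline
\end{array}$$
}%
Since $n\ge6$, every $\mu_i$ is $\pm\frac16$. This is again a contradiction.
\end{proof}

\begin{proposition}
\label{prop:list}
Let $n\ge6$. Then $\mu$ satisfies \eqref{eq:C} if and only if, up to order and
sign, it is in one of the cases {\rm (a)}, {\rm (b)}, {\rm (c)} of the
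Introduction.
\end{proposition}
\begin{proof}
Case (a) means that $\varphi(d)\le2$, and then \eqref{eq:C} always holds.

Let $\varphi(d)=4$. Condition \eqref{eq:C} says that $s\mu=(a_1,\dots,a_n)/d$
for some $s\ne\pm1$ and some positive integers $a_i$ with sum $d$. Since $n\ge6$,
we have $d\ne5$. For $d=8,10,12$, the units other than $\pm1$ are $\pm u$ with
$u=3,3,5$, respectively. This is case (b). The only element of (b) whose order
is smaller than its displayed denominator is $\frac5{12}(2,\dots,2)$, which
belongs to (a).

Let $\varphi(d)=6$, so that $d$ divides $d'=14$ or $d'=18$. Under \eqref{eq:C},
the two classes $\pm s\ne\pm1$ give conjugates $a/d'$ and $b/d'$ of $\mu$, where
$a_i$ and $b_i$ are positive integers with
$$\sum_ia_i=\sum_ib_i=d',\qquad b_i\equiv wa_i\pmod{d'}$$
for a unit $w\ne\pm1$. By exchanging $a$ and $b$, we may assume that
$(d',w)$ is $(14,11)$, $(14,3)$, $(18,13)$ or $(18,5)$.

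For $(14,11)$, we have $a_i+b_i\ge6$, which is incompatible with the total $28$.
For $(14,3)$, each $a_i+2b_i$ is divisible by $7$, and the total is $42$.
Hence $n=6$, and $(a_i,b_i)$ is $(1,3)$ or $(5,1)$. Up to order,
$$a=(1,1,1,1,5,5),\qquad b=(3,3,3,3,1,1).$$
For $d'=18$, we have $a_i+b_i\ge6$ for both values of $w$, and the total is $36$.
Hence $n=6$ and $a_i+b_i=6$. If $w=13$, every $a_i$ is $3$, and $d=6$, which is
excluded. If $w=5$, then $(a_i,b_i)$ is $(1,5)$ or $(4,2)$, and
$$a=(1,1,4,4,4,4),\qquad b=(5,5,2,2,2,2).$$
In each case $\pm\mu$ is the third pair of conjugates, namely $\pm5a/14$ or
$\pm7a/18$. This is case (c), and the displayed $a$ and $b$ show that
\eqref{eq:C} holds for it. By Lemma \ref{lem:bound}, there are no other solutions.
\end{proof}

\section{Discrete monodromy groups of $E(k,n)$}
For $F_D$ with signature $(1,q)$, we use the known classification.

\begin{fact}[\cite{DM}, \cite{Mo1}, \cite{Mo2}]
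\label{fact:DM}
Set $\mu^0=\frac1{12}(3,3,3,3,5,7)$.
\begin{itemize}
\item[(i)] The group $\G(2,\mu^0)$ is a non-arithmetic lattice in $PU(1,3)$.
\item[(ii)] If $n\ge6$, $|\mu|=2$ and $\G(2,\mu)$ is discrete, then either $\mu$
satisfies the arithmeticity condition \eqref{eq:C}, or $\mu$ is a permutation
of $\mu^0$.
\end{itemize}
\end{fact}

The subgroup $\we^2\G(2,\mu^0)$ of $\G(3,\mu^0)$ is discrete, so this case needs
a separate argument.

\begin{lemma}
\label{lem:36}
The group $\G(3,\mu^0)\subset PU(3,3)$ is not discrete.
\end{lemma}
\begin{proof}
Assume that it is discrete. We take $\delta$ as in the proof of
Lemma \ref{lem:resonant} with $T=\{1,2,3,4\}$, and $x\in V$ with $h(x,\delta)=1$.
The classes of $\De_1$ and $\De_2$ form a basis of $E$. The plane
$Y=\delta\wedge\delta^\perp$ in $\we^2V$ is totally isotropic, and
$$w_1=\delta\wedge x,\qquad w_2=\De_1\wedge\De_2$$
give a basis of $Y^\perp/Y$. We use it to identify $N_Y/[N_Y,N_Y]$ with
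$Y\oplus Y$. Let $g\in N_\delta$ and $\tau(g)=\xi$. By \eqref{eq:tau},
$\we^2g$ belongs to $N_Y$, and its class is $(\phi_1(\xi),\phi_2(\xi))$, where
$$\phi_1(\xi)=\delta\wedge\xi,\qquad
\phi_2(\xi)=\delta\wedge\bigl(h(\De_2,\xi)\De_1-h(\De_1,\xi)\De_2\bigr).$$
Both maps are $\R$-linear isomorphisms from $E$ to $Y$. By
Lemma \ref{lem:resonant}, the real span $\Sigma$ of the image of
$\G(3,\mu^0)\cap N_Y$ contains $(\phi_1(\xi),\phi_2(\xi))$ for every $\xi\in E$.

Set $\zeta=e^{2\pi\ii/12}$. The reflection $R_{\{1,2,3\}}$ multiplies $w_2$ by
$\zeta^9$. It fixes $w_1$ and all vectors of $Y$, since they are orthogonal to
$w_2$. Conjugation by it shows that $\Sigma$ is stable under
$(y_1,y_2)\mapsto(y_1,\zeta^{-9}y_2)$. Thus $\Sigma=Y\oplus Y$.

Take $\g\in M(\mu^0)$ with $h(\g\delta,\delta)\ne0$, and let $E_0$ be the
orthogonal complement of $\delta$ and $\g\delta$. Then $Y=\delta\wedge E_0$ and
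$\g Y=\g\delta\wedge E_0$ are paired perfectly. By Lemma \ref{lem:horo},
$\G(3,\mu^0)$ is a lattice.

Since $5\mu^0=\frac1{12}(3,3,3,3,1,11)$ is not definite, we can apply
Lemma \ref{lem:rigid} with $s=5$ to $R_{\{3,4,5\}}$. Its determinant is
$\zeta^{11}$, so we get $\zeta^{55}=\zeta^{\pm11}$. This is false, because
$\zeta^{55}=\zeta^7$.
\end{proof}

\begin{theorem}
\label{th:main}
Let $n\ge6$ and $2\le k\le n-2$, and let the exponents $\mu$ be real and
non-integral. The monodromy group $\G(k,\mu)$ of $E(k,n)$ is discrete if and only
if, modulo $\Z$ and up to order and a common sign, one of the following holds:
\begin{itemize}
\item[(a)] $4\mu=0$ or $6\mu=0$;
\item[(b)] $\mu=\frac ud(a_1,\dots,a_n)$, where $(u,d)=(3,8),(3,10),(5,12)$ and
$a_1,\dots,a_n$ are positive integers with sum $d$;
\item[(c)] $\mu=\frac1{14}(5,5,5,5,11,11)$ or $\mu=\frac1{18}(7,7,10,10,10,10)$;
\item[(d)] $\mu=\frac1{12}(3,3,3,3,5,7)$ and $k=2,4$.
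\end{itemize}
In the cases {\rm (a)}, {\rm (b)}, {\rm (c)}, it is contained in an arithmetic
lattice.
\end{theorem}
\begin{proof}
For (a), (b), (c), the assertions follow from Proposition \ref{prop:list} and
Lemma \ref{lem:basic} (i). Six points in general position in $\P^3$ lie on a unique
twisted cubic. Hence, for $(k,n)=(4,6)$, the construction of
Facts \ref{fact:wedge} identifies the two configuration spaces, and
$\G(4,\mu)=\we^3\G(2,\mu)$. Thus the groups in (d) are discrete by
Facts \ref{fact:DM} (i).

Conversely, let $\G(k,\mu)$ be discrete. By Lemma \ref{lem:basic}, $\G(2,\mu)$ is
discrete and $\mu$ is rational. If $\mu$ is definite, then $M(\mu)$ is finite, and
so is every $M(s\mu)$. An irreducible finite group has only definite nonzero
invariant Hermitian forms, so \eqref{eq:C} holds. If $\mu$ has higher rank,
\eqref{eq:C} holds by Theorem \ref{th:FD}; it is trivial for
$\mu=(\frac12,\dots,\frac12)$. In the remaining case, we may assume that $|\mu|=2$
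by changing the sign. By Facts \ref{fact:DM} (ii) and Lemma \ref{lem:36}, either
\eqref{eq:C} holds or we are in case (d). Proposition \ref{prop:list} now gives
the list.
\end{proof}

\begin{cor}
\label{cor:38}
Up to order and sign, there are exactly $38$ systems of exponents $\mu$ for which
the monodromy group of $F_D$ is a cocompact lattice in $PU(p,q)$ with $p,q\ge2$.
They are the two systems in {\rm (c)}, with signature $(2,2)$, and the $36$
systems $\frac ud(a_1,\dots,a_n)$ of Table \ref{tab:list}.
\end{cor}

\begin{table}[ht]
$$
\begin{array}{|c|l|c|}
\hline
(u,d)&\textrm{the parts }a_i\ge2\textrm{ of the partition of }d&(p,q)\\
\hline
(3,8)&\emptyset,\ (2),\ (2,2)&(2,n-4)\\
\hline
(3,10)&\emptyset,\ (2),\ (2,2),\ (2,2,2),\ (2,2,2,2),&(2,n-4)\\
&(3),\ (3,2),\ (3,2,2),\ (3,3)&\\
\hline
(5,12)&\emptyset,\ (2),\ (2,2),\ (2,2,2),\ (2,2,2,2)&(4,n-6)\\
\hline
(5,12)&(3),\ (3,2),\ (3,2,2),\ (3,2,2,2),\ (4),\ (4,2),\ (4,2,2)&(3,n-5)\\
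\hline
(5,12)&(3,3),\ (3,3,2),\ (3,3,2,2),\ (4,3),\ (4,3,2),\ (4,4),&(2,n-4)\\
&(5),\ (5,2),\ (5,2,2),\ (6),\ (6,2),\ (7)&\\
\hline
\end{array}
$$
\caption{Cocompact monodromy groups of higher rank}
\label{tab:list}
\end{table}

\begin{proof}
By Theorems \ref{th:FD} and \ref{th:main}, we must list the $\mu$ in (b) and (c)
with $3\le|\mu|\le n-3$. In (c), we have $|\mu|=3$. In (b), we have
$$|\mu|=u-j,\qquad j=\sum_{i=1}^n\Bigl\lfloor\frac{ua_i}d\Bigr\rfloor.$$
For $d=8,10$, the condition is $j=0$ and $n\ge6$. For $d=12$, it is $j\le2$ and
$n\ge8-j$. The five rows of the table are the solutions for $d=8$, for $d=10$, and
for $d=12$ with $j=0,1,2$. They contain $3$, $9$, $5$, $7$ and $12$ partitions.
\end{proof}

\begin{remark}
The elements of (b) with $n\ge6$ and $|\mu|=2$ or $|\mu|=n-2$ give nine
arithmetic lattices acting on balls. One of them is
$\frac5{12}(5,3,1,1,1,1)=\frac1{12}(1,3,5,5,5,5)$, which appears in \cite{Mo2} as
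an exception to the half-integrality condition. Thus these nine groups and the
$36$ groups of Table \ref{tab:list} belong to the same three families, indexed by
the partitions of $8$, $10$ and $12$.
\end{remark}

\end{document}
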